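\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ben}{\mathrm{Ben}}

\begin{document}

\title[Homotopy types of convex projective deformation spaces]{The homotopy types of the convex projective deformation spaces of closed hyperbolic 3-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convex real projective structures on a closed hyperbolic orbifold form a deformation space, on which projective duality acts as an involution.
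In dimension two this space is a cell, by theorems of Goldman and Choi--Goldman.

We determine the homotopy types that occur in dimension three: they are exactly those of the finite complexes with an involution having one fixed point.
We deduce that the component of the hyperbolic structure of a closed hyperbolic 3-manifold need not be contractible, and can have homology in arbitrarily high degrees.
The proof analyzes a forgetful map for orbifolds assembled in a suitable order from two tetrahedral blocks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathbb S^d$ be the sphere of rays in $\R^{d+1}$, with its automorphism group $\SL_\pm(d+1,\R)$.
An open subset $\Omega\subset\mathbb S^d$ is \textit{properly convex} if it is convex and bounded in some affine chart.
A \textit{convex projective structure} on a closed orbifold $\cO$ identifies $\cO$ with the quotient of such a set by a discrete group.
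We write $\cC(\cO)$ for the \textit{deformation space} of these structures.

Suppose that $\cO=\HH^d/\Gamma$ is hyperbolic.
The Klein model gives a point of $\cC(\cO)$, whose connected component is the \textit{Benoist component} $\Ben(\cO)$.
By theorems of Koszul \cite{Koszul} and Benoist \cite{Ben3}, it is an entire component of the space of conjugacy classes of representations of $\Gamma$, and all its points are discrete and faithful.
For $d=2$ it is the Hitchin component, and $\cC(\cO)=\Ben(\cO)$ is a cell \cite{Goldman,CG}.
Thus Benoist components are the counterparts of Hitchin components in higher dimensions; see \cite[Section~1]{CLMsurvey}.
This paper concerns their global topology.

\begin{question}\label{question}
Is the Benoist component of a closed hyperbolic 3-manifold always contractible?
Which homotopy types do the deformation spaces of closed hyperbolic 3-orbifolds have?
\end{question}

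In many known cases the Benoist component is a cell.
It is a point for infinitely many closed hyperbolic 3-manifolds \cite{HP}.
For Coxeter orbifolds based on truncation polytopes, Marquis proved that every component of $\cC(\cO)$ is a cell \cite{Marquis}.
Recent global results treat L\"obell polytopes \cite{Ko} and Coxeter cubes \cite{Seo}.
In the other direction, Ballas, Danciger, Lee and Marquis have announced closed hyperbolic 3-manifolds with a convex projective structure that is not a deformation of the hyperbolic one \cite{BDLM}, and there is a Coxeter 4-orbifold whose deformation space is a circle \cite[Theorem~10.7]{CLMfilling}.
Kapovich and Millson found arbitrary singularities in representation varieties of 3-manifold groups \cite{KM}, but their theorem is local and does not concern holonomies of convex structures.
To our knowledge, no closed hyperbolic manifold was known to have a noncontractible Benoist component.

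There is one general restriction.
Passing to the dual representation defines an involution of $\cC(\cO)$, called \textit{duality}, whose only fixed point is the hyperbolic structure.
Our main theorem says that, apart from finiteness, there is no other restriction.

\begin{theorem}\label{main}
Let $X$ be a finite simplicial complex with a simplicial involution that has exactly one fixed point.
Then there is a closed hyperbolic 3-orbifold $\cO$ such that $\cC(\cO)$, equipped with duality, is equivariantly homotopy equivalent to $X$.
Conversely, the deformation space of every closed hyperbolic 3-orbifold is equivariantly homotopy equivalent to such a complex.
\end{theorem}

\begin{corollary}\label{cor}
Let $Y$ be a finite connected simplicial complex.
\begin{enumerate}[\upshape(i)]
\item $Y$ is homotopy equivalent to a component of the deformation space of a closed hyperbolic 3-orbifold.
\item $Y\vee Y$ is homotopy equivalent to the Benoist component of a closed hyperbolic 3-orbifold.
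\end{enumerate}
Moreover, no algorithm decides whether the Benoist component of a given triangulated closed hyperbolic 3-orbifold is simply connected.
\end{corollary}

Smith theory then gives a negative answer to the first part of Question~\ref{question}.

\begin{theorem}\label{manifolds}
There are a constant $C$ and closed orientable hyperbolic 3-manifolds $M_n$, $n\geq1$, of volume at most $Cn$, such that
\[
\sum_{i\geq n}\dim H_i(\Ben(M_n);\Z/2)\geq4^n.
\]
\end{theorem}

The linear growth of the degree is optimal, since the rank of $\pi_1M$, and hence the dimension of $\cC(M)$, is at most linear in the volume \cite{Gelander}.
The exact classification in Theorem~\ref{main} uses orbifold singularities, including mirrors, and we do not prove it for manifolds.

Our method has features in common with the work of Choi and Park on orderable Coxeter polytopes \cite{CP}, which develops an idea of Hodgson recorded in \cite{Choi}.
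They forget the reflection data of a Coxeter polytope and recover them one facet at a time, in an order that makes each system of equations solvable.
Two steps of our proof have a similar form.
First, we fix a tetrahedron and solve successively for the vectors attached to its facets, allowing the eigenvalue $-1$ of the reflections to become any negative number.
This gives explicit coordinates for two orbifolds with boundary, which we call \textit{blocks}.
Second, we assemble blocks in an order in which the parameters of each are determined by those of its predecessors, up to free variables.
The map that forgets all but the initial parameters is then a trivial bundle over its image, and we are able to prescribe that image.

The decomposition along turnovers follows Marquis's decomposition along triangles \cite{Marquis}.
Garc\'ia and Porti proved that turnover funnels stay totally geodesic under deformation \cite{GP}, and one of our blocks is a compact analogue of the cusped orbifold studied by Porti and Tillmann \cite{PT}.
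Encoding equations by small configurations is the strategy of Mn\"ev's universality theorem \cite{Mnev}.

\subsection{Outline of the Paper}
Section~\ref{sec:def} collects the general facts that we use.
Section~\ref{sec:blocks} parametrizes the representations of the blocks, and Section~\ref{sec:glue} describes the deformation space of an orbifold assembled from them.
Section~\ref{sec:proof} proves the results stated above.
Section~\ref{sec:examples} gives two examples.

\section{Deformation spaces of convex projective structures}\label{sec:def}

In this section, $\cO=\HH^d/\Gamma$ is a closed hyperbolic orbifold with $d\in\{2,3\}$.
We use the same letter for a subset of $\mathbb S^d$ and the cone over it.

\begin{definition}
A representation $\rho:\Gamma\to\SL_\pm(d+1,\R)$ is \textit{convex} if it is faithful and $\rho(\Gamma)$ acts properly discontinuously and cocompactly on a properly convex open set $\Omega\subset\mathbb S^d$.
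The space $\cC(\cO)$ is the space of convex representations modulo conjugation.
\end{definition}

\begin{theorem}[Koszul \cite{Koszul}, Benoist \cite{Ben0,Ben1,Ben3}; see \cite{CLMsurvey}]\label{benoist}
The convex representations form a union of components of $\mathrm{Hom}(\Gamma,\SL_\pm(d+1,\R))$.
Each convex representation $\rho$ has the following properties.
\begin{enumerate}[\upshape(i)]
\item It is absolutely irreducible, and $\Omega$ is unique up to sign.
A deformation of $\rho$ is induced by a continuous deformation of $\Omega$ and of the projective structure on the quotient orbifold.
\item The set $\Omega$ is strictly convex, and $\partial\Omega$ is equivariantly homeomorphic to $\partial\HH^d$.
The attracting point in $\partial\Omega$ of an element of infinite order spans the eigenspace of its eigenvalue of largest modulus, and this eigenvalue is greater than $1$.
\item The dual representation is convex.
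Unless $\Omega$ is an ellipsoid, the Zariski closure of $\rho(\Gamma)$ contains $\SL(d+1,\R)$.
\end{enumerate}
\end{theorem}

Finitely many trace functions embed $\cC(\cO)$ as a semialgebraic subset of a Euclidean space; see \cite[Section~2]{CLMsurvey}.
Duality and the automorphisms of $\Gamma$ act semialgebraically.
A semialgebraic set with a semialgebraic involution admits an equivariant deformation retraction onto a finite simplicial complex with a simplicial involution \cite{PS}.
The converse part of Theorem~\ref{main} therefore follows from the next standard observation.

\begin{lemma}\label{selfdual}
For $d=3$, the hyperbolic structure is the only fixed point of duality.
\end{lemma}

\begin{proof}
A representation is conjugate to its dual exactly when it preserves a nondegenerate bilinear form.
For a convex representation, this forces $\Omega$ to be an ellipsoid by Theorem~\ref{benoist}(iii), and Mostow rigidity applies.
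\end{proof}

\section{The turnover and the two blocks}\label{sec:blocks}

In Section~\ref{sec:turnover}, we find coordinates on the deformation space of a turnover.
In Sections~\ref{sec:T} and~\ref{sec:H}, we compute the relations that the two blocks impose on the coordinates of their boundary components.

\subsection{The turnover}\label{sec:turnover}
For $n=3,4$, let
\[
G_n=\langle g_{ij},\ 1\leq i,j\leq n\mid g_{ij}g_{jk}=g_{ik},\ g_{ij}^4=1\rangle.
\]
This is the rotation subgroup of the Coxeter group on $r_1,\ldots,r_n$ with all labels $4$, where $g_{ij}=r_ir_j$.
A \textit{quarter-turn} is a linear map conjugate to the direct sum of a plane rotation of order $4$ and an identity map.

Suppose that linear automorphisms $g_{ij}$ of an $n$-dimensional space satisfy $g_{ij}g_{jk}=g_{ik}$.
A basis $e_1,\ldots,e_n$ is \textit{adapted} if $g_{ij}e_l=e_l$ whenever $l\notin\{i,j\}$.
The vector $g_{jk}e_j$ is then independent of $k\neq j$.
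We write it as $\sum_i b_{ij}e_i$ and put $B=(b_{ij})$.
Rescaling the basis conjugates $B$ by a diagonal matrix.
Let $h_j$ be the linear map that sends $e_j$ to this vector and fixes the other basis vectors.
Evaluation on the basis gives $g_{ij}h_j=h_i$.

\begin{definition}
The matrix $B$ is \textit{standard} if, for some $q>0$,
\begin{equation}\label{standard}
b_{jj}=-q,\qquad b_{ij}>0,\qquad b_{ij}b_{ji}=1+q^2\qquad(i\neq j).
\end{equation}
\end{definition}

As in \cite{CP}, these equations are solved one column at a time: the entries above the diagonal are determined by the earlier columns, and those below it are arbitrary positive numbers.
Every standard matrix defines a representation of $G_n$ by $g_{ij}=h_ih_j^{-1}$.
Indeed, for $i\neq j$ this map fixes $e_l$ for $l\notin\{i,j\}$, and
\begin{equation}\label{gij}
\begin{aligned}
g_{ij}e_i&=-qe_i+b_{ji}e_j+\sum_{l\neq i,j}b_{li}e_l,\\
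g_{ij}e_j&=-b_{ij}e_i+qe_j+q^{-1}\sum_{l\neq i,j}(b_{lj}+b_{li}b_{ij})e_l.
\end{aligned}
\end{equation}
Its $(i,j)$-block has trace $0$ and determinant $1$, so it is a quarter-turn.
We set
\[
p=\log q,\qquad x_{ijk}=\log\frac{b_{ij}b_{jk}b_{ki}}{b_{ji}b_{kj}b_{ik}}.
\]
These numbers are invariant under diagonal conjugation.

Let $\Sigma$ be the \textit{turnover} given by the sphere with three cone points of order $4$.
Its fundamental group is
\[
\Delta=G_3=\langle a,a'\mid a^4=a'^4=(a^{-1}a')^4=1\rangle,\qquad a=g_{31},\quad a'=g_{32}.
\]
A standard $3\times3$ matrix is determined up to diagonal conjugation by $p$ and $x=x_{123}$.
We denote the resulting representation of $\Delta$ by $\rho_{p,x}$.

\begin{lemma}\label{turnover}
The map $(p,x)\mapsto[\rho_{p,x}]$ is a homeomorphism $\R^2\to\cC(\Sigma)$.
The dual of $\rho_{p,x}$ is conjugate to $\rho_{-p,-x}$.
\end{lemma}

\begin{proof}
For $q=1$ and $b_{ij}=\sqrt2$, the maps $h_j$ are the reflections in the sides of a hyperbolic triangle with angles $\pi/4$.
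Thus $\rho_{0,0}$ is convex, and so is every $\rho_{p,x}$ by Theorem~\ref{benoist}.
The map is injective because the fixed lines of the three rotations determine the adapted basis up to scale.
It is proper because \eqref{gij} gives
\[
\operatorname{tr}\rho_{p,x}(aa')=1+2q+2q^{-2}+2q^{-2}(1+q^2)^{3/2}\cosh(x/2).
\]
By \cite[Theorem~A]{CG}, the space $\cC(\Sigma)$ is an open $2$-cell.
The image is closed, and it is open by invariance of domain, which proves the first assertion.

Write $h_j=\mathrm{Id}-e_j^*\otimes v_j$, so that $(e_i^*(v_j))=\mathrm{Id}-B$.
The $v_j$ span a nonzero invariant subspace, and hence form a basis.
We have $h_j^{-1}=\mathrm{Id}-q^{-1}e_j^*\otimes v_j$.
The basis dual to $(v_j)$ is therefore adapted to the dual representation, and its matrix has diagonal entries $-q^{-1}$ and off-diagonal entries $q^{-1}b_{ji}$.
\end{proof}

A representation of $\Delta$ on $\R^4$ has \textit{type} $(p,x)$ if it is conjugate to $\rho_{p,x}\oplus1$.

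\begin{lemma}\label{covector}
Let $\Delta$ act on $\R^4$ so that $a$, $a'$ and $a^{-1}a'$ are quarter-turns.
If $\Delta$ does not act trivially on the fixed plane of $a^{-1}a'$, then it fixes a nonzero covector.
In particular, if $\Delta$ fixes a vector $e\neq0$ and acts on $\R^4/\R e$ by $\rho_{p,x}$, then the representation has type $(p,x)$.
\end{lemma}

\begin{proof}
By hypothesis there is a vector $u$ with $au=a'u\neq u$.
The two-dimensional images of $a-\mathrm{Id}$ and $a'-\mathrm{Id}$ both contain $au-u$.
Some covector $\varphi\neq0$ thus vanishes on both, and it is fixed.
In the last assertion, irreducibility of $\rho_{p,x}$ gives both the hypothesis and $\varphi(e)\neq0$.
\end{proof}

\subsection{The block $T$}\label{sec:T}
Each block $Y$ will be a compact hyperbolic 3-orbifold with totally geodesic boundary and fundamental group $\Gamma_Y$.
Its boundary components, called \textit{ports}, are identified with $\Sigma$, and each comes with an embedding $\Delta\to\Gamma_Y$.
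A representation $\Gamma_Y\to\SL_\pm(4,\R)$ is \textit{admissible} if it fixes no nonzero vector and its restriction to each port has a type.
The hyperbolic holonomy is admissible, with all types equal to $(0,0)$.

Take the hyperbolic tetrahedron with dihedral angles $\pi/4$, truncated orthogonally at its four hyperideal vertices.
Let $T$ be its double along the hexagonal faces.
Then $\Gamma_T=G_4$.
The four ports are the copies of $G_3$ on the ordered triples of indices
\[
(1,2,3),\quad(2,1,4),\quad(3,4,1),\quad(4,3,2).
\]

\begin{proposition}\label{T}
The conjugacy classes of admissible representations of $\Gamma_T$ are parametrized by the tuples $(p,x_1,\ldots,x_4)\in\R^5$ with $x_1+x_2+x_3+x_4=0$.
The $k$-th port has type $(p,x_k)$.
\end{proposition}

\begin{proof}
Given an admissible representation, let $e_l$ span the fixed line of the port that omits $l$.
These lines are distinct, since any two port groups generate $G_4$.
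The images of $e_1,e_2,e_3$ in $\R^4/\R e_4$ thus span the fixed lines of the three rotations in some $\rho_{p,x}$.
Hence $e_1,\ldots,e_4$ is an adapted basis.
Each principal $3\times3$ submatrix of $B$ describes the action of a port on a quotient $\R^4/\R e_l$, so it is diagonally conjugate to a standard matrix.
The equalities in \eqref{standard} follow, and $b_{ij}b_{jk}b_{ki}>0$ for distinct $i,j,k$.
Rescale the basis so that $b_{1j}=b_{j1}>0$ for $j>1$.
Then $B$ is standard, and it is uniquely determined by the representation.

Conversely, a standard matrix gives an admissible representation by Lemma~\ref{covector}.
With the above normalization, $x_{123}$, $x_{214}$ and $x_{341}$ are the logarithms of $b_{23}/b_{32}$, $b_{42}/b_{24}$ and $b_{34}/b_{43}$.
They are arbitrary, they determine $B$ once $p$ is given, and their sum is $-x_{432}$.
\end{proof}

\subsection{The block $H$}\label{sec:H}
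By Andreev's theorem, there is a unique orthogonally truncated hyperbolic tetrahedron with angle $\pi/2$ along the edges $12$ and $34$, and angle $\pi/8$ along the other four edges.
Here the digits denote hyperideal vertices.
The rotation $a$ through $\pi/2$ about $12$ carries the face $123$ to $124$, and the rotation $b$ through $\pi/2$ about $34$ carries $134$ to $234$.
Let $H$ be the result of these identifications.
The four remaining edges form one cycle of total angle $\pi/2$, so Poincar\'e's theorem gives
\[
\Gamma_H=\langle a,b\mid a^4=b^4=(a^{-1}b^{-1}ab)^4=1\rangle.
\]
The truncation triangles at $1,2$ form the first port, and those at $3,4$ form the second.
The generators $(a,a')$ of $\Delta$ are sent to $(a,b^{-1}ab)$ and to $(b,a^{-1}ba)$, respectively.

Define
\begin{equation}\label{psi}
z(t)=\frac1{\cosh^2(t/2)},\qquad \omega(t)=1+\frac1{\sqrt{1-t/2}},\qquad
\psi(u,v)=\int_0^v\omega\bigl(z(u)z(t)\bigr)\,dt.
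\end{equation}
The function $\psi$ is analytic, even in $u$ and odd in $v$.
Since $\omega\geq2$ on $[0,1]$, each $\psi(u,\cdot)$ is a diffeomorphism of $\R$.

\begin{proposition}\label{H}
The conjugacy classes of admissible representations of $\Gamma_H$ are parametrized by $(p_1,p_2)\in\R^2$.
The two ports have types $(p_1,\psi(p_1,p_2))$ and $(p_2,\psi(p_2,p_1))$.
\end{proposition}

\begin{proof}
We first put the generators in a normal form, then compute the matrix of the first port, and finally solve the equation that makes this matrix standard.

Given an admissible representation, let $e_1$ and $e_3$ span the fixed lines of the two ports, and put $e_2=be_1$ and $e_4=ae_3$.
Then $a$ fixes $e_1,e_2$, while $b$ fixes $e_3,e_4$, and $a^{-1}b^{-1}ab$ fixes $e_1,e_3$.
Neither $e_2$ nor $e_3$ lies in $\R e_1$, since otherwise the quarter-turn $b$ would fix $e_1$.
Their images in $\R^4/\R e_1$ therefore span the fixed lines of $g_{31}$ and $g_{12}$ for the first port.
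The image of $e_4=g_{31}e_3$ is outside their span, because a standard matrix has $b_{13}\neq0$.
Thus $e_1,\ldots,e_4$ is a basis, and there are numbers $y_i$ such that
\begin{equation}\label{normal}
\begin{aligned}
a&:(e_1,e_2,e_3,e_4)\mapsto(e_1,\ e_2,\ e_4,\ -e_3+y_1e_1+y_2e_2),\\
b&:(e_1,e_2,e_3,e_4)\mapsto(e_2,\ -e_1+y_3e_3+y_4e_4,\ e_3,\ e_4).
\end{aligned}
\end{equation}
The $y_i$ are unique up to $(y_1,y_2,y_3,y_4)\mapsto(ty_1,ty_2,y_3/t,y_4/t)$ with $t\neq0$.
The fixed line of $g_{32}=b^{-1}ab$ in the quotient is spanned by $b^{-1}e_1=-e_2+y_3e_3+y_4e_4$.
Hence $y_4\neq0$, and we may assume $y_4>0$.

For any maps of the form \eqref{normal} with $y_4>0$, the images of $b^{-1}e_1,e_2,e_3$ are an adapted basis of $\R^4/\R e_1$.
Applying $a^{-1}$, $b^{-1}a^{-1}b$ and $a$ to these three vectors, respectively, we find
\begin{equation}\label{B}
B=\begin{pmatrix}
-q&y_1y_3-1-q&1/y_4\\
y_2y_3-1-q&-q&1/y_4\\
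(1+q^2)y_4&(1+q^2)y_4&-q
\end{pmatrix},\qquad q=\frac{y_3}{y_4}.
\end{equation}
In the admissible case, $B$ is diagonally conjugate to a standard matrix.
Since $b_{13},b_{23}>0$, it is itself standard, and so all $y_i$ are positive.

Now let the $y_i$ be any positive numbers.
Put $p_1=\log(y_3/y_4)$, $p_2=\log(y_1/y_2)$, $C_k=\cosh(p_k/2)$ and $R=\sqrt{y_1y_2y_3y_4}$.
Then
\[
b_{12}=\sqrt q\,(Re^{p_2/2}-2C_1),\qquad b_{21}=\sqrt q\,(Re^{-p_2/2}-2C_1).
\]
The equation $b_{12}b_{21}=1+q^2$ becomes $R^2-4C_1C_2R+2=0$.
Its roots are
\[
R_\pm=2C_1C_2(1\pm D),\qquad D=\sqrt{1-z(p_1)z(p_2)/2}.
\]
The sum $b_{12}+b_{21}$ has the sign of $RC_2-2C_1$.
This is positive for $R_+$, and negative for $R_-=2/R_+<1/(C_1C_2)$.
Thus $B$ is standard exactly when $R=R_+$, and $(p_1,p_2)$ then determines the $y_i$ up to the rescaling above.

When $R=R_+$, the commutator fixes $e_1,e_3$ and induces a quarter-turn of $\R^4/\R e_1$, so it is a quarter-turn.
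We therefore have a representation of $\Gamma_H$.
The condition $R=R_+$ is symmetric in the two ports, so this representation is admissible by Lemma~\ref{covector}.

Finally, substitution of $R_+$ shows that the first port has
\[
x=\log\frac{b_{12}}{b_{21}}
=p_2+\log\frac{DC_2+\sinh(p_2/2)}{DC_2-\sinh(p_2/2)}
=p_2+2\operatorname{arsinh}\frac{\sinh(p_2/2)}{\sqrt{1-z(p_1)/2}}.
\]
This vanishes at $p_2=0$, and its derivative in $p_2$ is $1+1/D=\omega(z(p_1)z(p_2))$.
Hence $x=\psi(p_1,p_2)$.
The second port is treated by symmetry.
\end{proof}

For both blocks we now have \textit{standard representatives}, normalized by $b_{1j}=b_{j1}$ for $T$ and by $y_4=1$ for $H$.
They depend continuously on the parameters.
A matrix commuting with one of them preserves every line $\R e_i$, and the nonzero coefficients force it to be scalar.
Moreover, the bases above come from kernels of constant dimension.
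Thus the parameters of an admissible representation, and locally a matrix conjugating it to its standard representative, depend continuously on the representation.

Let $\iota_1$ be the automorphism of $\Delta$ that exchanges $a$ and $a'$, and let $\iota_2$ invert both.
They are induced by the reflections in the diagonals of the fundamental rhombus of $\Sigma$, and they generate a Klein four-group $J$.

\begin{lemma}\label{J}
The actions of $\iota_1$ and $\iota_2$ on $\cC(\Sigma)$ are $(p,x)\mapsto(p,-x)$ and $(p,x)\mapsto(-p,x)$, respectively.
\end{lemma}

\begin{proof}
The automorphism $\iota_1$ exchanges the indices $1$ and $2$.
The automorphism $\iota_2$ is induced on the first port of $H$ by $(a,b)\mapsto(a^{-1},b)$.
In \eqref{normal}, this exchanges $e_3$ with $e_4$ and $y_3$ with $y_4$, so it replaces $(p_1,p_2)$ by $(-p_1,p_2)$.
Every type occurs at this port, and $\psi$ is even in its first variable.
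\end{proof}

\section{Assemblies of blocks}\label{sec:glue}

In this section, we show that the relations of Section~\ref{sec:blocks} describe the whole deformation space of an orbifold built from blocks.

\begin{definition}
An \textit{assembly} consists of finitely many copies of $T$ and $H$, an involution of the set of their ports, and a label in $J$ for each orbit of this involution.
Two paired ports are glued by their label.
A self-paired port is glued to itself by its label, and becomes a mirror if the label is trivial.
We require the resulting closed hyperbolic orbifold $\cO=\HH^3/\Gamma$ to be connected.
\end{definition}

Let $P(\cO)$ be the space of choices of parameters for all blocks such that each label carries the type of one port to the type of its partner.

\begin{proposition}\label{forget}
Restriction to the blocks defines a forgetful map $\kappa:\cC(\cO)\to P(\cO)$.
There is a homeomorphism $\cC(\cO)\cong P(\cO)\times\R^k$ under which $\kappa$ is the projection, where $k$ is the number of pairs of distinct ports.
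The map $\kappa$ carries duality to multiplication by $-1$.
\end{proposition}

The factor $\R^k$ consists of the bending deformations of Johnson and Millson \cite{JM}.
We show that $\kappa$ is defined in Section~\ref{sec:restrict}, construct convex representations in Section~\ref{sec:convex}, and finish the proof in Section~\ref{sec:fibers}.

\subsection{Restriction to the blocks}\label{sec:restrict}

\begin{lemma}\label{restriction}
A convex representation of $\Gamma$ is admissible on every block.
\end{lemma}

\begin{proof}
A rotation of order $4$ in $\Gamma$ fixes a point of $\Omega$.
Its image is conjugate to $1\oplus A$ with $A\in\mathrm O(3)$, and radial projection conjugates its action on $\partial\Omega$ to that of $A$ on the unit sphere.
This action has order $4$ and has fixed points, so the image is a quarter-turn.
Its fixed plane meets $\Omega$, and hence is not fixed pointwise by an infinite subgroup.
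Applying Lemma~\ref{covector} to the representation and its dual, we see that each port group $\Delta$ fixes a covector $\varphi\neq0$ and a vector $e\neq0$.

The covector $\varphi$ vanishes on the attracting points of $\Delta$, and thus on its limit circle.
By strict convexity, $\Omega\cap\ker\varphi$ is an open disc.
The group $\Delta$ acts properly on it.
This action is faithful and cocompact, since $\Delta$ is virtually a closed surface group and has no nontrivial finite normal subgroup.
By Lemma~\ref{turnover}, the representation on $\ker\varphi$ is some $\rho_{p,x}$.
It is irreducible, so $e\notin\ker\varphi$ and the port has type $(p,x)$.

If a block group fixed a nonzero vector, its limit set in the boundary of the dual domain would lie in a projective plane, hence in a circle.
This is impossible, since that limit set contains disjoint circles.
\end{proof}

\subsection{Convexity of the glued structures}\label{sec:convex}
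The group $\Gamma$ is the fundamental group of a graph of groups.
There is a vertex group $\Gamma_Y$ for each block, an edge group $\Delta$ for each orbit of ports, and a terminal vertex group $\Delta\rtimes_\iota\Z/2$ for each self-paired port with label $\iota$.
A conjugacy class of homomorphisms from $\Gamma$ is therefore given by homomorphisms $\rho_Y$ from the block groups, together with one element $\tau$ for each orbit of ports, such that
\begin{equation}\label{intertwine}
\tau\rho_{Y'}(\delta)\tau^{-1}=\rho_Y(\iota\delta)\qquad(\delta\in\Delta).
\end{equation}
Here $Y,Y'$ contain the two ports, and $\tau^2=1$ is required for a self-paired port.
These data are taken up to a separate conjugation in each block.

Let $\widehat Y$ be the closed orbifold obtained by making every port of $Y$ a mirror.
A standard representative $\rho_Y$ extends to the group of $\widehat Y$: the new involution at a port is sent to $r=\mathrm{Id}-2\varphi\otimes e$, where $e$ and $\varphi$ are fixed by the port and $\varphi(e)=1$.
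The parameter space is a vector space whose origin is the hyperbolic holonomy.
By Theorem~\ref{benoist}, all these extensions are convex, and we may choose their invariant cones $\Omega_Y$ continuously.

The mirrors cut $\Omega_Y$ into chambers in the same way as they cut $\HH^3$.
Distinct mirrors have disjoint closures in $\mathbb S^3$, by Theorem~\ref{benoist}(ii).
Let $K_Y$ be the $\Gamma_Y$-invariant chamber, including its \textit{walls}.
For each wall $W=\Omega_Y\cap\ker\varphi$, choose signs so that $\varphi\leq0$ on $K_Y$ and $\varphi(e)=1$.
We call $e$ the \textit{outer pole} of $W$.

Suppose that the $\rho_Y$ are standard representatives.
A solution $\tau\in\SL_\pm(4,\R)$ of \eqref{intertwine} is a \textit{gluing map} if it carries the wall of the port of $Y'$ to the wall of the port of $Y$, and the outer pole of the first to a negative multiple of the outer pole of the second.
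By Theorem~\ref{benoist}(i) in dimension two, gluing maps exist exactly when the types match.
They then form a single orbit of the group of maps acting by $t>0$ on $\ker\varphi$ and by $t^{-3}$ on $e$.
For a self-paired port, $\tau^2$ belongs to this group, which commutes with $\tau$, so exactly one gluing map is an involution.

The next lemma is a version of the convex gluing theorems of \cite{Goldman,BDL}.

\begin{lemma}\label{convex}
Standard representatives and gluing maps, with $\tau^2=1$ at self-paired ports, define a convex representation of $\Gamma$.
\end{lemma}

\begin{proof}
For a wall $W$ of $K_Y$, consider the open convex cones $U_W^\pm=W\pm\R_{>0}e$.
We first prove that
\begin{equation}\label{nest}
K_Y\setminus W\subset U_W^-,\qquad U_{W'}^+\subset U_W^-\quad\text{for every other wall $W'$ of $K_Y$}.
\end{equation}
The projection $\pi=(\mathrm{Id}+r)/2$ maps $\Omega_Y$ into $W$ by convexity, which gives the first inclusion.
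In particular $W'\subset U_W^-$.
For the second inclusion, it is thus enough to show that the outer pole $e'$ of $W'$ satisfies $\varphi(e')\leq0$ and $\pi(e')\in\overline W$.

Let $r'$ and $\varphi'$ belong to $W'$.
Every nonzero $w\in\overline W$ has $\varphi'(w)<0$, so $e'$ is a positive multiple of $r'w-w$.
The convex set $\Omega_Y\cap\{\varphi'>0\}$ misses $W$ and has $W'$ in its closure, so $\varphi$ is negative on it.
Taking $w\in W$, we obtain $\varphi(r'w)<0$ and hence $\varphi(e')<0$.
Next, let $\eta$ be a functional on $\ker\varphi$ that is nonnegative on $W$ and vanishes at some nonzero $w\in\overline W$.
Then $\eta(\pi(r'w))\geq0$, so $\eta(\pi(e'))\geq0$.
Such functionals cut out $\overline W$, which proves \eqref{nest}.

The lifts of the blocks to $\HH^3$ form the vertices of a tree.
The gluing maps assign to each vertex a projective copy of a chamber, equivariantly under $\Gamma$.
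Adjacent chambers share a wall, at which $U^+$ and $U^-$ are exchanged.
By \eqref{nest} and induction on distance in the tree, all chambers on one side of a wall $W$ lie in $W\cup U_W^-$, and all those on the other side lie in $W\cup U_W^+$.
Thus distinct chambers meet only in common walls.
Their union $\Omega$ is open, and they form a locally finite cover of it.

A segment from $U_W^-$ to $U_W^+$ meets $W$.
A segment joining two chambers can therefore be split at the walls between them into segments that lie in single chambers.
Hence $\Omega$ is convex.
Since $\overline\Omega\subset\overline W+\R e$, a linear subspace of $\overline\Omega$ lies in $\R e$ for every wall.
Different ports of a block have different fixed lines, so $\Omega$ is properly convex.
Finally, there are finitely many orbits of chambers, and the stabilizer of each acts on it faithfully, properly and cocompactly.
The same therefore holds for $\Gamma$ acting on $\Omega$.
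\end{proof}

\subsection{The fibers of the forgetful map}\label{sec:fibers}

\begin{proof}[Proof of Proposition~\ref{forget}]
The map $\kappa$ is defined by Lemma~\ref{restriction}, and its behavior under duality follows from Lemma~\ref{turnover}.
The choices of gluing maps in Lemma~\ref{convex} form a principal $\R^k$-bundle over $P(\cO)$; local sections exist because \eqref{intertwine} is a linear system of constant rank.
This bundle is trivial, since $\R^k$ is contractible.
We obtain a continuous map $P(\cO)\times\R^k\to\cC(\cO)$.
It is injective, because the centralizer of a standard representative in $\SL_\pm(4,\R)$ is $\{\pm\mathrm{Id}\}$, and the negative of a gluing map is not a gluing map.

To prove surjectivity, take a convex representation with domain $\Omega$ and conjugate each block to its standard representative.
In these coordinates, the limit set of $\Gamma_Y$ has two equivariant embeddings, in $\partial\Omega$ and in $\partial\Omega_Y$.
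They agree up to sign at attracting points, and hence everywhere.
The sign is constant because the action on the limit set is minimal.
We make it positive by changing the sign of the conjugating matrix.

Now consider two adjacent lifts of blocks and the corresponding chambers.
The wall of each is the relative interior of the convex hull of the same limit circle in $\partial\Omega$, so the two walls agree.
The limit sets of the two lifts lie on opposite sides of this circle, as they do in $\partial\HH^3$.
The chambers thus lie on opposite sides of the wall, and their outer poles are opposite.
Hence every $\tau$ is a gluing map.
The conjugating matrices can be chosen continuously near a given representation, so the inverse map is continuous.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

In Section~\ref{sec:networks}, we encode certain assemblies by graphs.
In Section~\ref{sec:ordered}, we build graphs whose equations can be solved in order.
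We prove Theorem~\ref{main} in Section~\ref{sec:realize} and Theorem~\ref{manifolds} in Section~\ref{sec:manifolds}.

\subsection{Networks}\label{sec:networks}

\begin{definition}
A \textit{network} is a finite connected multigraph with at least one edge and no loops, in which each edge $e$ has a sign $\varepsilon_e$, and each vertex is declared \textit{ordinary}, \textit{free} or \textit{pinned}.
Its \textit{solution space} $Z$ consists of the real tuples $(p_v)$ such that $p_v=0$ at each pinned vertex, and
\begin{equation}\label{balance}
\sum_{e=vu}\varepsilon_e\,\psi(p_v,p_u)=0
\end{equation}
at each ordinary or pinned vertex $v$.
\end{definition}

\begin{proposition}\label{network}
For each network with $m$ edges, there is an assembly $\cO$ of at most $6m$ blocks such that $\cC(\cO)\cong Z\times\R^l$ for some $l$.
The projection to $Z$ carries duality to multiplication by $-1$.
\end{proposition}

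\begin{proof}
For a vertex $v$ of degree $d$, take $d$ copies of $T$, and one more if $v$ is free or pinned.
Arrange them cyclically, gluing the second port of each to the first port of the next by $\iota_1$.
The two remaining ports of the extra copy are self-paired, with label $1$ if $v$ is free and with label $\iota_1\iota_2$ if $v$ is pinned.
This leaves $2d$ ports at $v$.
For each edge $e=vu$, attach two copies of $H$, with their first ports at $v$ and their second ports at $u$.
Use the label $\iota_2$ at the first ports if $\varepsilon_e=-1$, and $\iota_1$ in all other cases.
The number of blocks is at most $4m+(m+1)\leq6m$.

By Proposition~\ref{T} and Lemma~\ref{J}, all copies of $T$ at $v$ have the same parameter $p_v$.
These numbers determine the parameters of the copies of $H$.
By Proposition~\ref{H} and the parities of $\psi$, each of the two ports at $v$ used by an edge $e=vu$ has
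\[
x=-\varepsilon_e\,\psi(p_v,p_u).
\]
The equations $x_1+\cdots+x_4=0$ can be solved around the cycle at $v$ exactly when the $x$-coordinates of the ports outside the cycle have sum zero.
The solutions then have one free parameter.

At an ordinary vertex, this condition is \eqref{balance}.
At a pinned vertex, the self-paired ports must have type $(0,0)$, so we get $p_v=0$ and \eqref{balance}.
At a free vertex, the two mirrors have arbitrary $x$-coordinates, so we get a second free parameter and no equation.
Thus $P(\cO)$ is the product of $Z$ and a vector space, and Proposition~\ref{forget} applies.
\end{proof}

\subsection{Solving the equations in order}\label{sec:ordered}
Let $\xi=\psi(0,\cdot)$, an odd analytic diffeomorphism of $\R$.
Define analytic functions $\beta$ and $F$ on $\R^2$ by
\[
\psi\bigl(u,\beta(u,v)\bigr)=2\psi(u,v),\qquad
F\bigl(\xi(u),\xi(v)\bigr)=2\xi(v)-\xi\bigl(\beta(u,v)\bigr).
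\]
Then $F$ is even in its first variable and odd in its second.
Put $f(s)=F(s,s)$.

\begin{lemma}\label{functions}
\begin{enumerate}[\upshape(i)]
\item $F(s,s')=0$ if and only if $ss'=0$.
\item There are an integer $N$ and a number $\lambda>0$ such that the zero set of $\theta(s)=f(s)-Nf(f(s))$ is $\{0,\lambda,-\lambda\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By definition, $F$ vanishes on both axes.
Let $u\neq0$ and $v>0$, and write $\beta=\beta(u,v)$ and $\mu(t)=\omega(z(u)z(t))$.
Then $\int_0^v\mu=\int_v^\beta\mu$.
The Taylor coefficients of $\omega$ are positive, so $t\omega'(t)/\omega(t)$ is strictly increasing on $(0,1]$ by the Cauchy--Schwarz inequality.
Since $z(u)<1$, it follows that $\omega(t)/\omega(z(u)t)$ is strictly increasing there.
Hence $m(t)=\omega(z(t))/\mu(t)$ is strictly decreasing for $t>0$, and
\[
F(\xi(u),\xi(v))=\int_0^v m\mu-\int_v^\beta m\mu>0.
\]
This proves (i).

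The odd function $f$ is thus positive on $(0,\infty)$, and $f'(0)=0$ because $F$ vanishes on the axes.
Let $L=\int_0^\infty(\omega(z(t))-2)\,dt$, a finite positive number.
Convexity of $\omega$ gives $0\leq\psi(u,v)-2v\leq Lz(u)$ for $v\geq0$.
As $v\to\infty$, we therefore have $\beta(v,v)=2v+o(1)$, while $\xi(v)=2v+L+o(1)$.
Consequently $f(s)\to L$ as $s\to\infty$.

Consider $f$ on $[0,\infty)$ and $f(t)/t$ on $[0,\sup f]$.
Both are analytic, vanish at $0$, and have a positive lower bound outside every neighborhood of $0$.
Each therefore takes every sufficiently small positive value exactly once.
For large $N$, the equation $f(t)/t=1/N$ has a unique solution $t_N\in(0,\sup f]$, and $t_N\to0$.
For $s>0$, the equation $\theta(s)=0$ is then equivalent to $f(s)=t_N$, which has exactly one solution when $N$ is large.
\end{proof}

Fix $N$ and $\lambda$ from now on.
Call a function on $\R^n$ \textit{constructible} if it is obtained from the coordinate functions by repeatedly taking integer linear combinations and applying $F$.
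Call a subset of $\R^n$ \textit{constructible} if it is the common zero set of finitely many such functions.
These sets are closed under finite intersections, and by Lemma~\ref{functions}(i) under finite unions.
They include the rational linear subspaces and, by Lemma~\ref{functions}(ii), the sets $\ell^{-1}\{0,\pm\lambda\}$ for integer linear forms $\ell$.

\begin{proposition}\label{constructible}
For every constructible set $A\subset\R^n$, there is an assembly $\cO$ with $\cC(\cO)\cong A\times\R^l$ for some $l$, such that the projection to $A$ carries duality to multiplication by $-1$.
\end{proposition}

\begin{proof}
We build a network, calling $s_v=\xi(p_v)$ the \textit{value} of a vertex $v$.
Start with $n$ free vertices, whose values are the coordinates of $\R^n$.
Given integers $n_v$, we may add a pinned vertex joined to each $v$ by $|n_v|$ edges with the sign of $n_v$.
Its equation is $\sum n_vs_v=0$.
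It does not change the equation at any ordinary vertex, because $\psi(p_v,0)=0$.
In this way we can impose linear equations, or give a new vertex any integer linear combination of earlier values.

Suppose that $s$ is an earlier value and that a free vertex $v$ has value $s'$.
Add an ordinary vertex $u$ with value $s$, and a free vertex $v'$.
Join $u$ to $v$ by two positive edges and to $v'$ by one negative edge.
The equation at $u$ has the unique solution $p_{v'}=\beta(p_u,p_v)$.
We can now add a free vertex with value $2s_v-s_{v'}=F(s,s')$.

Repeating these steps, we obtain vertices whose values are the functions defining $A$, and we impose that these values vanish.
To make the network connected, we also add a free vertex whose value is the sum of the coordinates.
Each new value is a continuous function of the earlier ones.
Thus forgetting all but the first $n$ values is a homeomorphism $Z\to A$ that commutes with $-1$.
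Proposition~\ref{network} completes the proof.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:realize}

\begin{proof}[Proof of Theorem~\ref{main}]
The converse was proved in Section~\ref{sec:def}.
If $X$ is a point, apply Proposition~\ref{constructible} to $\{0\}\subset\R$.
Otherwise, let $\nu$ be the involution and subdivide so that its fixed point is a vertex.
Then $X=X'\cup\operatorname{cone}(X'')$, where $X'$ is the complement of the open star of that vertex and $X''\subset X'$ is its link.
If the link is empty, the cone is a point.
Since $\nu$ acts freely on $X'$, we may subdivide $X'$ further so that no vertex is joined to its image by a path of at most two edges in $X'$.

Choose one vertex from each orbit in $X'$, and send these vertices to $\lambda$ times the standard basis vectors of $\R^n$.
Send their images under $\nu$ to the opposite vectors, and the cone point to $0$.
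This embeds $X$ equivariantly in $\R^n$.
For a simplex $\sigma$ of $X'$, let $V_\sigma$ be its linear span, and let $\ell_\sigma$ be a signed sum of coordinates that equals $\lambda$ on $\sigma$.
Put
\[
A_\sigma=V_\sigma\cap\{\ell_\sigma=\lambda\},\qquad D_\sigma=V_\sigma\cap\{\ell_\sigma=0\},\qquad A_\varnothing=\varnothing.
\]
For a subcomplex $Q\subset X'$, let $A(Q)=\bigcup_{\sigma\in Q}A_\sigma$.
Define
\[
K=\bigcup_{\sigma\in X'}D_\sigma\cup\bigcup_{\sigma\in X''}V_\sigma,\qquad A=A(X')\cup K.
\]
The set $A$ contains $X$.
It is constructible, since $A_\sigma\cup A_{\nu\sigma}\cup D_\sigma=V_\sigma\cap\ell_\sigma^{-1}\{0,\pm\lambda\}$.

By the choice of subdivision, a simplex $\sigma'$ of $X'$ cannot meet both $\sigma$ and $\nu\sigma$.
Hence $V_\sigma\cap V_{\sigma'}$ is either $V_{\sigma\cap\sigma'}$, on which $\ell_\sigma=\ell_{\sigma'}$, or $V_{\nu\sigma\cap\sigma'}$, on which $\ell_\sigma=-\ell_{\sigma'}$.
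It follows that
\[
A_\sigma\cap A_{\sigma'}=A_{\sigma\cap\sigma'},\qquad
D_\sigma\cap A_{\sigma'}=\varnothing,\qquad
V_\sigma\cap A_{\sigma'}=A_{\sigma\cap\sigma'}\cup A_{\nu\sigma\cap\sigma'}.
\]
In particular, $A(X')\cap K=A(X'')$.

Retract each $A_\sigma$ onto $\sigma$ by replacing negative barycentric coordinates by zero and renormalizing.
These maps agree on intersections, and the straight-line homotopy shows that $A(Q)$ deformation retracts onto $Q$.
The set $K$ is a cone and is therefore contractible.
Thus the inclusion $X\to A$ is a homotopy equivalence on each of the two pieces and on their intersection.
All these sets are polyhedra, so $X\to A$ is a homotopy equivalence.

Proposition~\ref{constructible} now gives equivariant maps $X\to A\leftarrow\cC(\cO)$ that are homotopy equivalences.
Each of the three spaces has exactly one fixed point, by Lemma~\ref{selfdual} in the case of $\cC(\cO)$.
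By the equivariant Whitehead theorem, both maps are equivariant homotopy equivalences.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{main} to $Y\sqcup Y\sqcup\{\mathrm{pt}\}$ and to $Y\vee Y$, with the involution exchanging the two copies.
Since $N$ is a fixed integer, the assembly can be computed from $Y$, and so can a triangulation of it.
If $Y$ is a presentation complex of a group, then $Y\vee Y$ is simply connected exactly when the group is trivial.
By the Adian--Rabin theorem \cite{Rabin}, triviality of finitely presented groups is undecidable.
\end{proof}

\subsection{Passing to manifolds}\label{sec:manifolds}
We chose cone points of order $4$ so that the singularities can be removed by double covers.

\begin{lemma}\label{tower}
Every assembly is covered by a closed orientable hyperbolic 3-manifold through a tower of at most eleven double covers.
\end{lemma}

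\begin{proof}
If there are self-paired ports, take two copies of the assembly and glue each such port to its copy by its label.
After this double cover, we may assume that no port is self-paired.

Let $E$ be the Heisenberg group over $\Z/4$.
It has order $64$, generators $\alpha_1,\alpha_2$ of order $4$, and central commutator $\zeta=[\alpha_1,\alpha_2]$ of order $4$.
The eight signed permutations of the generators act on $E$; let $Q$ be the semidirect product, of order $2^9$.
Call a homomorphism $\Delta\to Q$ \textit{good} if it sends $a$ to some $\alpha_i^{\pm1}\zeta^k$ and $a^{-1}a'$ to $\zeta^{\pm1}$.
This property is preserved by $J$.
All good homomorphisms are conjugate in $Q$: the signed permutations are transitive on the eight pairs $(\alpha_i^{\pm1},\zeta^{\pm1})$, and conjugation in $E$ changes $k$ arbitrarily.

Map $\Gamma_H$ to $Q$ by $(a,b)\mapsto(\alpha_1,\alpha_2)$.
Map $\Gamma_T$ to $Q$ by $g_{ij}\mapsto\eta_i\eta_j^{-1}$, where $(\eta_1,\ldots,\eta_4)=(1,\zeta,\alpha_1,\alpha_1\zeta)$.
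These homomorphisms are good on all ports, so \eqref{intertwine} can be solved in $Q$, and they combine to a homomorphism $\Gamma\to Q$.
The singular locus of each block consists of arcs of order $4$ that end on ports.
Hence every torsion element of $\Gamma$ is conjugate to a power of $a$, $a'$ or $a^{-1}a'$ in some port.
The images of these three elements have order $4$, so the kernel is torsion-free.
Since $|Q|=2^9$, the kernel is reached by at most nine double covers.
One more double cover ensures orientability.
\end{proof}

For a space $S$, write $b_{\geq n}(S)=\sum_{i\geq n}\dim H_i(S;\Z/2)$.

\begin{lemma}\label{smith}
If $\cO'\to\cO$ is a double cover of closed hyperbolic 3-orbifolds, then $b_{\geq n}(\Ben(\cO'))\geq b_{\geq n}(\Ben(\cO))$ for every $n$.
\end{lemma}

\begin{proof}
Let $\Gamma'\subset\Gamma$ be the fundamental groups.
The group $\Gamma/\Gamma'$ acts on $\cC(\cO')$, and restriction maps $\cC(\cO)$ into the fixed set.
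Suppose that $[\rho']$ is fixed, and let $\Omega$ be its domain.
By Theorem~\ref{benoist}(i), for each $\gamma\in\Gamma$ there is a unique $\rho(\gamma)\in\SL_\pm(4,\R)$ that preserves $\Omega$ and satisfies
\[
\rho(\gamma)\rho'(\delta)\rho(\gamma)^{-1}=\rho'(\gamma\delta\gamma^{-1})\qquad(\delta\in\Gamma').
\]
It depends continuously on $\rho'$, and uniqueness shows that $\rho$ is a representation extending $\rho'$.
Its kernel is a finite normal subgroup of $\Gamma$, hence trivial, so $\rho$ is convex.
Thus restriction is a homeomorphism onto the fixed set, and $\Ben(\cO)$ is a component of the fixed set in $\Ben(\cO')$.

The Smith--Floyd inequality states that $b_{\geq n}(S^{\Z/2})\leq b_{\geq n}(S)$ for a finite simplicial complex $S$ with a simplicial involution \cite[Chapter~III]{Bredon}.
It applies to $\Ben(\cO')$ through the equivariant retraction of Section~\ref{sec:def}.
\end{proof}

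\begin{proof}[Proof of Theorem~\ref{manifolds}]
The constructible set
\[
A=\{(s_1,s_2)\in\R^2\mid F(\theta(s_1),\theta(s_2))=0\}
\]
consists of three horizontal and three vertical lines.
It is connected and has first Betti number $4$, so $A^n$ is connected and $b_{\geq n}(A^n)=4^n$.
The set $A^n$ is defined by $n$ copies of one equation.
The network built for it in Proposition~\ref{constructible} thus has $O(n)$ edges.
The resulting assembly $\cO_n$ has volume $O(n)$ and satisfies $\Ben(\cO_n)=\cC(\cO_n)\simeq A^n$.
Let $M_n$ be the cover given by Lemma~\ref{tower}, which has degree at most $2^{11}$, and apply Lemma~\ref{smith} at each step of the tower.
\end{proof}

\section{Examples}\label{sec:examples}

The first example illustrates the formulas for the block $H$.
The second describes a deformation space with three components.

\subsection{An integral representation of $\Gamma_H$}
Take $(y_1,y_2,y_3,y_4)=(2,3,3,1)$ in \eqref{normal}.
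Then $q=3$, and \eqref{B} becomes the standard matrix
\[
B=\begin{pmatrix}-3&2&1\\5&-3&1\\10&10&-3\end{pmatrix}.
\]
The first port therefore has type $(\log3,\log\frac25)$.
On the other hand, $p_2=\log\frac23$ and $z(p_1)=\frac34$, so
\[
\psi(p_1,p_2)=\log\tfrac23-2\operatorname{arsinh}\tfrac1{\sqrt{15}}=\log\tfrac23-\log\tfrac53=\log\tfrac25,
\]
in agreement with Proposition~\ref{H}.

\subsection{Components with the homotopy type of a circle}
Let $A\subset\R^3$ be defined by
\[
\theta(s_1+s_2+s_3)=0,\qquad F(s_1,F(s_2,s_3))=0.
\]
This is the intersection of the three parallel planes $s_1+s_2+s_3\in\{0,\pm\lambda\}$ with the union of the coordinate planes.
The middle plane contains three concurrent lines, while each of the other two contains the three lines bounding a triangle.
The corresponding orbifold has a contractible Benoist component and exactly two further components.
These are exchanged by duality, and each is homotopy equivalent to a circle.
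A Benoist component in dimension three never has this homotopy type, because an involution with exactly one fixed point forces the Euler characteristic to be odd.

\end{document}
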